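\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\bff}{\mathbf f}
\newcommand{\bP}{\mathbf P}
\newcommand{\bH}{\mathbf H}
\newcommand{\bM}{\mathbf M}
\newcommand{\bE}{\mathbf E}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Failure of soliton resolution for wave maps]{Failure of soliton resolution with fixed profiles for critical wave maps}
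\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the critical wave maps equation from $\R^{2+1}$ to the round sphere $S^2$ has smooth global solutions of finite energy of the form
\[
u(t)=U(t)+u_L(t)+o(1),
\]
where $u_L$ is a free wave and $U(t)$ is a harmonic map whose shape changes forever. Such solutions exist arbitrarily close to every harmonic map of degree $d\ge2$. There are also solutions which consist of one soliton along one sequence of times and of $d$ solitons along another. Thus soliton resolution, in the form known for equivariant maps, is false without symmetry. The energy can be taken arbitrarily close to $8\pi$, which is optimal for this phenomenon.
\end{abstract}

\maketitle

\section{Introduction}

We study the long time behavior of energy critical wave maps into the round sphere, and ask whether their solitons must eventually settle down. A wave map $u:\R^{2+1}\to S^2\subset\R^3$ is a critical point of $\int(|u_t|^2-|\nabla u|^2)\,dx\,dt$, that is, a solution of
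\begin{equation}\label{eq:WM}
\Box u=(|\nabla u|^2-|u_t|^2)u,\qquad \Box=\partial_t^2-\Delta .
\end{equation}
The conserved energy
\[
E(u)=\frac12\int_{\R^2}\big(|u_t|^2+|\nabla u|^2\big)\,dx
\]
is unchanged by rescaling space and time. The static solutions of finite energy are the harmonic maps. In a stereographic coordinate they are the rational functions of $z=x_1+ix_2$ or of $\bar z$, and those of degree $\pm d$ have energy $4\pi d$. Call two maps \emph{congruent} if they differ by a similarity of the plane and an isometry of the sphere. All harmonic maps of degree $\pm1$ are congruent. In each degree $d\geq 2$ there is a continuum of congruence classes, which we refer to as shapes.

Solutions of small energy are globally regular \cite{Tao}. By the work of Struwe \cite{St} in the equivariant case and of Sterbenz and Tataru \cite{ST} in general, a solution which blows up or fails to scatter contains a Lorentz transformed harmonic map, which appears after rescaling along a sequence of times. Blow up does occur \cite{KST,RS,RR}, and the scale of the soliton is remarkably flexible. Krieger, Schlag and Tataru \cite{KST} constructed co-rotational solutions which concentrate at scale $t^{1+\nu}$ for $\nu>\frac12$, and Gao and Krieger \cite{GK} reached all $\nu>0$. For small $\nu$, the stability of such solutions under non-equivariant perturbations is studied in \cite{KMS}. Jendrej, Lawrie and Rodriguez \cite{JLR} traced the rate back to the radiation. Pillai \cite{Pi1,Pi2} obtained global solutions whose scale can be prescribed in a large class of functions, including oscillating ones.

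The soliton resolution conjecture asserts that nothing but such symmetry parameters can go on varying. For a global solution it predicts a free wave $u_L$ of finite energy and finitely many \emph{fixed} profiles $U_1,\dots,U_J$, each a Lorentz transform of a nonconstant harmonic map, such that
\begin{equation}\label{eq:SR}
\Big\|\nabla u(t)-\nabla u_L(t)-\sum_{j=1}^J\nabla U_j^t\Big\|_{L^2}\longrightarrow0\qquad(t\to\infty).
\end{equation}
Here $U_j^t$ is congruent to $U_j$, with scale $\lambda_j(t)$ and center $x_j(t)$, and
\[
\frac{\lambda_j}{\lambda_k}+\frac{\lambda_k}{\lambda_j}+\frac{|x_j-x_k|}{\lambda_j}\to\infty\qquad (j\neq k).
\]
For equivariant maps this is a theorem. It was proved along a sequence of times in \cite{Co,JiK}, and for all times by Duyckaerts, Kenig, Martel and Merle \cite{DKMM} in the co-rotational class and by Jendrej and Lawrie \cite{JL} in every equivariance class. Equivariant examples with several solitons are constructed in \cite{JK,KP,HK}. Without symmetry, Grinis \cite{Gr} obtained a resolution along a sequence of times strictly inside the light cone, and blow up solutions with energy slightly above $4\pi$ are resolved in \cite{DJKM}. In the opposite direction, Engelstein and Mendelson \cite{EM} adapted an example of Topping \cite{To} to build a smooth target for which the bubble depends on the sequence of times. Their mechanism is a winding of the map in that specially designed target.

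We show that \eqref{eq:SR} is false for the round sphere. Write $u\simeq U+u_L$ if $u_L$ is an $\R^3$-valued free wave of finite energy, $U(t)$ is a harmonic map for each $t$, and
\[
\|\nabla(u-u_L)(t)-\nabla U(t)\|_{L^2}+\|\partial_t(u-u_L)(t)\|_{L^2}\longrightarrow0\qquad(t\to\infty).
\]

\begin{theorem}\label{thm:number}
Let $d\ge2$ and $\delta>0$. There is a smooth wave map $u:[0,\infty)\times\R^2\to S^2$ with $E(u)<4\pi d+\delta$ such that $u\simeq U+u_L$, where $U(t)$ has the stereographic coordinate
\[
R_{b(t)}\Big(\frac z{\lambda(t)}\Big),\qquad R_b(z)=\frac{z^{d-1}}{z^d-b}.
\]
The functions $\lambda,b$ are positive and continuous, and
\[
\liminf_{t\to\infty}b(t)=0,\qquad\limsup_{t\to\infty}b(t)=\infty .
\]
Along suitable sequences of times, $u$ therefore consists of radiation and
\begin{itemize}
\item a single soliton of degree $d$,
\item $d$ separated solitons of degree one,
\item two concentric solitons, of degrees $1$ and $d-1$, at separated scales.
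\end{itemize}
It admits no decomposition \eqref{eq:SR}.
\end{theorem}

The failure is not tied to a special family of solitons.

\begin{theorem}\label{thm:shape}
Let $U_*$ be any harmonic map of degree $\pm d$ with $d\ge2$, and let $\delta>0$. There is a smooth wave map $u$ on $[0,\infty)\times\R^2$ with
\[
\sup_{t\ge0}\big(\|\nabla u(t)-\nabla U_*\|_{L^2}+\|u_t(t)\|_{L^2}\big)<\delta
\]
such that $u\simeq U+u_L$, where $U(t)$ takes the value $U_*$, as well as a fixed value not congruent to $U_*$, at arbitrarily large times. It admits no decomposition \eqref{eq:SR}.
\end{theorem}

Both results come from a general statement about the motions that a soliton can perform. Let $\cM\subset\C^{2d}$ be the set of pairs $m=(p,q)$ of coprime polynomials with $q$ monic of degree $d$ and $\deg p<d$. Let $U_m$ be the harmonic map with stereographic coordinate $p/q$. Every harmonic map of degree $\pm d$ has this form, up to an isometry of the sphere. We denote by $a$ the coefficient of $z^{d-1}$ in $p$, so that $p/q=a/z+O(z^{-2})$. For a tangent vector $X=(\dot p,\dot q)$ put
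\[
\pi_m(X)=q\dot p-p\dot q,\qquad W_m=|p|^2+|q|^2 .
\]
Then $\pi_m$ is an isomorphism onto the polynomials of degree at most $2d-1$, and the top coefficient of $\pi_m(X)$ is $\dot a$. Call $X$ \emph{vertical} if $\dot a=0$. The kinetic energy form
\[
\langle X,Y\rangle=\int_{\R^2}\pi_m(X)\overline{\pi_m(Y)}\,W_m^{-2}\,dx
\]
converges absolutely if one of the two vectors is vertical. Call $X$ \emph{horizontal} if $\langle X,Y\rangle=0$ for all vertical $Y$. The horizontal vectors at $m$ form a complex line, parametrized by $\dot a$.

\begin{theorem}\label{thm:main}
Let $d\ge1$ and $\delta>0$, and let $\Gamma:[0,\infty)\to\cM$ be any smooth curve with horizontal velocity. There are a smooth wave map $u$ on $[0,\infty)\times\R^2$ and a continuous increasing function $s(t)\to\infty$ such that
\[
u\simeq U_{\Gamma(s(t))}+u_L,\qquad E(u)=4\pi d+E(u_L),\qquad E(u_L)<\delta .
\]
\end{theorem}

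The curve $\Gamma$ is allowed to leave every compact subset of $\cM$.

\section{Some remarks on the result}

Below energy $8\pi$ there is room for at most one soliton, necessarily of degree $\pm1$. Hence no change of shape can take place there, and the energies in Theorems \ref{thm:number} and \ref{thm:shape} are optimal in this sense.

Our solutions stay close to the set of harmonic maps, modulo radiation. They do not contradict a resolution along a sequence of times, or one in which both the solitons and their number may depend on time. They show that a general theorem must take such a weaker form. The solutions absorb incoming radiation at all times. We make no claim about localized data, or about the corresponding question at a finite blow up time.

The mechanism is as follows. A slowly moving soliton is expected to follow a geodesic of the kinetic energy metric \cite{Ma}; see \cite{Sp} for a proof on the torus over the adiabatic time scale. On the plane the parameter $a$ has infinite inertia, and it is usually regarded as frozen \cite{Wa}. But the divergence is only logarithmic, and an incoming wave of very small energy can move $a$ at will. In degree one this changes only the scale and the orientation. That is the freedom exploited in \cite{JLR,Pi1,Pi2}, from which we take the idea of steering a soliton by a free wave. In higher degree the remaining parameters react to the motion of $a$, and for slow motions they follow the horizontal direction. We prove that for $d\geq2$ this direction is never a dilation. So the flexibility of the scale turns into a flexibility of the shape.

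Like the constructions in \cite{KST,GK}, the proof has two stages.
\begin{itemize}
\item We first build an approximate solution whose error decays faster than every power of $t$. Each step of the iteration consists of a wave equation, an ordinary differential equation for the vertical parameters, and an elliptic equation. We track only weighted bounds for the derivatives, and we sum the corrections by Borel's method. This organization is close to the gluing constructions in \cite{Hi,Ka}.
\item We then solve for the remainder backward from $t=\infty$. Instead of spectral theory we use an energy estimate, based on the Bogomol'nyi factorization of the linearized operator as in \cite{RS,RR}. In a holomorphic trivialization, the first order factor commutes with the time derivative. As a result the estimate loses only a fixed power of $t$, although the soliton changes shape and may degenerate.
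\end{itemize}

\section{Construction of an approximate solution}\label{sec:approx}

Write $r=|x|$ and $\rho=(1+r^2)^{1/2}$. Greek indices are raised with $\mathrm{diag}(1,-1,-1)$. We measure the degeneration of $m\in\cM$ by
\[
\kappa(m)=\sup_z\big(W_m\rho^{-2d}+\rho^{2d}W_m^{-1}\big).
\]
The coefficients of $m$ are $O(\kappa^{1/2})$. The determinant of $\pi_m$ is, up to sign, the resultant $\prod_{q(z)=0}p(z)$, whose modulus is at least $\kappa^{-d/2}$. For a small constant $c_d$,
\begin{equation}\label{eq:kappa}
|m'-m|\le c_d\kappa(m)^{-1}\quad\Longrightarrow\quad m'\in\cM,\quad\kappa(m')\le4\kappa(m).
\end{equation}

Fix a smooth cutoff $\chi=\chi(x/t)$ which equals $1$ for $r\le t/8$ and $0$ for $r\ge t/4$. Given a curve $m(t)$ with $\kappa(m(t))\lesssim\log t$, put
\[
\bff=(f_1,f_2)=\big(\chi p,\ z^d+\chi(q-z^d)\big),\qquad\bff^\perp=(\bar f_2,-\bar f_1),\qquad W=|\bff|^2 .
\]
For large $t$ the vector $\bff$ has no zeros. Define $A_\alpha$, $B_\alpha$ and the unitary connection $D_\alpha$ by
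\[
\partial_\alpha\bff=A_\alpha\bff+B_\alpha\bff^\perp,\qquad D_\alpha=\partial_\alpha-A_\alpha+\bar A_\alpha .
\]
Then $\partial_\alpha\bff^\perp=\bar A_\alpha\bff^\perp-\bar B_\alpha\bff$, and
\begin{equation}\label{eq:curv}
A_\alpha+\bar A_\alpha=\partial_\alpha\log W,\qquad[D_\alpha,D_\beta]=2(B_\alpha\bar B_\beta-B_\beta\bar B_\alpha).
\end{equation}
In particular $[D_z,D_{\bar z}]=2(|B_z|^2-|B_{\bar z}|^2)$.

In a stereographic coordinate $R$, equation \eqref{eq:WM} reads
\begin{equation}\label{eq:R}
\Box R-\frac{2\bar R}{1+|R|^2}\,\partial^\alpha R\,\partial_\alpha R=0 .
\end{equation}
For $R=P_1/P_2$ and $\omega_\alpha=P_2\partial_\alpha P_1-P_1\partial_\alpha P_2$, it becomes
\[
\partial^\alpha\omega_\alpha=2|\bP|^{-2}(\bar\bP\cdot\partial^\alpha\bP)\,\omega_\alpha ,
\]
which is valid also at the poles of $R$. We look for a solution with $\bP=\bff+\eta\,\bff^\perp$, where $\eta$ is complex valued. With $\Omega_\alpha=B_\alpha+D_\alpha\eta+\bar B_\alpha\eta^2$ we find
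\[
\omega_\alpha=W\Omega_\alpha,\qquad\frac{\bar\bP\cdot\partial_\alpha\bP}{|\bP|^2}=A_\alpha-\eta\bar B_\alpha+\frac{\bar\eta\,\Omega_\alpha}{1+|\eta|^2}.
\]
So the wave maps equation is $\cE(m,\eta)=0$, where
\begin{equation}\label{eq:E}
\begin{split}
\cE(m,\eta)&=D^\alpha\Omega_\alpha+2\eta\bar B^\alpha\Omega_\alpha-\frac{2\bar\eta}{1+|\eta|^2}\Omega^\alpha\Omega_\alpha\\
&=e_m+\cL_m\eta+\cN_m(\eta).
\end{split}
\end{equation}
Here $e_m=D^\alpha B_\alpha$. By \eqref{eq:curv} the linear part is
\begin{equation}\label{eq:L}
\begin{split}
\cL_m\eta&=D^\alpha D_\alpha\eta+2\bar B^\alpha B_\alpha\eta-2B^\alpha B_\alpha\bar\eta\\
&=D_t^2\eta-4D_zD_{\bar z}\eta+(2|B_t|^2-8|B_{\bar z}|^2)\eta-2(B_t^2-4B_zB_{\bar z})\bar\eta .
\end{split}
\end{equation}
Up to complex conjugations and smooth functions of $\eta$ as coefficients, $\cN_m(\eta)$ is a sum of terms
\begin{equation}\label{eq:N}
\eta^2e_m,\qquad\eta B^\alpha D_\alpha\eta,\qquad\eta^3B^\alpha B_\alpha,\qquad\eta D^\alpha\eta D_\alpha\eta .
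\end{equation}
For $r\ge t/4$ we have $B=0$ and $R=(\bar z/z)^d\eta$, and $\cE$ is $(z/\bar z)^d$ times the left side of \eqref{eq:R}. For $r\le t/8$ the vector $\bff=(p,q)$ is holomorphic. There $B_{\bar z}=0$, $-4D_zD_{\bar z}=L_m$ and $e_m=\cT[m]/W_m$, where
\[
L_m\eta=-4W_m\partial_z\big(W_m^{-2}\partial_{\bar z}(W_m\eta)\big),\qquad
\cT[m]=\pi_m(\ddot m)-2\frac{\bar p\dot p+\bar q\dot q}{W_m}\pi_m(\dot m).
\]
We regard $L_m$ and $\cT[m]$ as defined on the whole plane.

To describe the function spaces we use the weights
\[
v=t+r,\qquad w=1+|t-r|,\qquad\sigma=1+(t-r)_+ .
\]
Let $Z^l$ stand for any product of at most $l$ of the translations, the rotation, the Lorentz boosts and the scaling field. These fields commute with $\Box$ up to constant multiples of $\Box$. For $r\ge t/4$ we have the standard bounds \cite{Ho}
\begin{equation}\label{eq:null}
\begin{gathered}
|\nabla_{t,x}^lf|\lesssim w^{-l}\sum|Z^lf|,\\
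|Z^l(\partial^\alpha f\partial_\alpha g)|\lesssim(vw)^{-1}\sum|Z^{l+1}f|\sum|Z^{l+1}g| .
\end{gathered}
\end{equation}

\begin{defi}
All functions are smooth on $t\ge T_*$, for a large fixed $T_*$. The following bounds are required for all $k,l\ge0$ and all $\epsilon>0$, with constants depending on $k,l,\epsilon$.
\begin{itemize}
\item $f=O(j,i)$ means $|\partial_t^k\nabla^lf|\lesssim t^{-j-k+\epsilon}\rho^{i-l}$ for $r\le t/2$. The space $\cI^{j,i}$ consists of those $f=O(j,i)$ which are supported in $r\le t/4$.
\item $f\in\cA^j$ means $f=O(j+2,2)$ and $|Z^lf|\lesssim v^{-\frac12}\sigma^{\frac12-j+\epsilon}$ for $r\ge t/4$.
\item $f\in\cB^j$ means $f=O(j+2,0)$ and $|Z^lf|\lesssim v^{-\frac52}w^{-1}\sigma^{\frac32-j+\epsilon}$ for $r\ge t/4$.
\item $\nu\in\cS^j$ means that $\nu=\nu(t)$ and $|\partial_t^k\nu|\lesssim t^{-j-k+\epsilon}$.
\end{itemize}
\end{defi}

These are Fr\'echet spaces. The corrections will lie in $\cA^j$ and the errors in $\cB^j$. Note that $O(j,i)$ implies $O(j-1,i-1)$, and that the two are equivalent for functions supported in $r\ge t/8$. Powers of $\kappa$ are absorbed by the factor $t^\epsilon$.

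\begin{theorem}\label{thm:approx}
Let $\Gamma$ be as in Theorem \ref{thm:main}, and let $\delta>0$. There are an increasing function $s(t)\to\infty$, a curve $m(t)$ in $\cM$ and a function $\eta_*$, defined for $t\ge T_*$, with the following properties. We write $\kappa=\kappa(m(t))$, and $N\geq0$ is arbitrary.
\begin{itemize}
\item[(i)] $\kappa\lesssim\log t$, and $\kappa^N\big(|m-\Gamma(s)|+|(t\partial_t)^km|\big)\to0$ for every $k\ge1$.
\item[(ii)] $\eta_*=\eta_0+\eta_1$ with $\eta_0\in\cI^{2,1}$, $\eta_1\in\cA^1$, and
\begin{equation}\label{eq:sharp}
|\eta_0|+\rho|\nabla\eta_0|\lesssim_N\kappa^{-N}t^{-2}\rho^{3/2}.
\end{equation}
\item[(iii)] There is $\psi\in\cA^1$ with $\Box\psi\in\cB^1$ and $\sup_t\|\nabla_{t,x}\psi\|_{L^2}<\delta$, such that
\[
\big\|\nabla_{t,x}\big((\bar z/z)^d\eta_*-\psi\big)\big\|_{L^2(r\ge t/4)}\to0 .
\]
\item[(iv)] The error $\cE(m,\eta_*)$ and each of its derivatives is $O(v^{-N})$.
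\end{itemize}
\end{theorem}

For any curve satisfying (i), the definitions give, with $x$ denoting a spatial index,
\begin{equation}\label{eq:coeff}
\begin{gathered}
A_x=O(0,-1),\qquad B_x=O(0,-2),\\
A_t,\ B_t=O(1,-1),\qquad e_m=O(2,-1).
\end{gathered}
\end{equation}
Changing the curve by an element of $\cS^j$ with $j\geq 1$ changes each of these functions by $t^{-j}$ times a function with the same bound. The same is true of the coefficients of $L_m$ and $\cT[m]/W_m$.

\subsection{The motion of the soliton}

Write $m=(a,n)$ with $n\in\C^{2d-1}$, and define the moments
\[
M_m(F)=\Big(\int_{\R^2}F\,\bar z^k\,W_m^{-1}\,dx\Big)_{0\le k\le2d-2}.
\]
An integration by parts shows that $M_m(L_m\eta)=0$ for compactly supported $\eta$. The leading error can therefore be removed by an elliptic correction only if
\[
\cR[m]:=M_m(\cT[m]/W_m)=0 .
\]
The polynomials $\pi_m(0,\dot n)$ are exactly those of degree at most $2d-2$. Hence the linear map $J(m):\dot n\mapsto M_m(\pi_m(0,\dot n)/W_m)$ is invertible, and the horizontal vectors have the form $(\dot a,h(m)\dot a)$. It follows that
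\begin{equation}\label{eq:red}
\cR[m]=J(m)\Big\{\frac d{dt}\big(\dot n-h(m)\dot a\big)-g(m)[\dot m,\dot m]\Big\},
\end{equation}
where $g(m)$ is a quadratic form over $\R$. The functions $J$, $J^{-1}$, $h$, $g$ are smooth. Their derivatives of any fixed order are bounded by a power of $\kappa(m)$.

\begin{lemma}\label{lem:slow}
There are an increasing function $s(t)\to\infty$ and a solution $m_0(t)$ of $\cR[m_0]=0$, defined for large $t$, which satisfy property \textup{(i)}.
\end{lemma}

\begin{proof}
Put $K(s)=\max_{[0,s]}\kappa(\Gamma)$ and $\theta(s)=c_de^{-s-K(s)}$. Let $\eps(s)\in(0,\frac14]$ be smooth and nonincreasing, with each derivative bounded by a universal constant. By mollifying a step function, we can choose $\eps$ below any given positive continuous function. Below, $C(s)$ and $C_k(s)$ are increasing continuous functions which depend only on $\Gamma$. We choose $\eps$ so small that
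\begin{gather*}
C\eps^{1/2}\le1,\qquad e^{\int_0^sC}\eps^{1/2}\le\tfrac12e^{-s}\theta,\qquad 4K(s+1)\eps(s)\le1,\\
K^NC_k\eps\to0\quad\text{for all }N,k .
\end{gather*}
Let a prime denote the derivative in $\tau=\log t$, and define $s$ by $s'=\eps(s)$, $s|_{\tau=0}=0$.

We look for $m=\Gamma(s)+(0,y)$. Put $\xi=n'-h(m)a'$. Since $\Gamma$ is horizontal, \eqref{eq:red} vanishes if and only if
\[
y'=\xi+\big(h(m)-h(\Gamma(s))\big)a',\qquad\xi'=\xi+g(m)[m',m'] .
\]
Solve this system backward from $y=\xi=0$ at a large time $\tau_1$. As long as $|y|\le\theta$ and $|\xi|\le\eps$, we have
\[
|\xi'-\xi|\le C\eps^2\le\eps^{3/2},\qquad|dy/ds|\le C|y|+|\xi|/\eps .
\]
Since $\eps$ is nonincreasing, the first inequality gives $|\xi|\le\eps^{3/2}\le\eps/2$. The second then gives
\[
|y(s)|\le\int_s^\infty e^{\int_0^{s_1}C}\eps(s_1)^{1/2}\,ds_1\le\theta(s)/2 .
\]
Thus the solution exists on $[0,\tau_1]$. Letting $\tau_1\to\infty$ along a subsequence, we obtain a solution $m_0$ on $[0,\infty)$ with the same bounds.

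Differentiating the system gives $|\partial_\tau^km_0|\le C_k(s)\eps(s)$ for $k\geq1$, by induction. Finally, by \eqref{eq:kappa}, for $s\geq1$ we have $\tau\ge1/\eps(s-1)\ge4K(s)\ge\kappa(m_0)$.
\end{proof}

For the rest of this section, $L$, $\cL$, $M$ and $\kappa$ refer to the curve $m_0$.

\subsection{The first correction}

\begin{lemma}\label{lem:inner}
Let $F$ satisfy the bounds $F=O(j,-1)$ on the whole plane, and suppose that $M(F)=0$ for all $t$. There is $\zeta\in\cI^{j,1}$ such that $L\zeta-\chi F$ is supported in $r\geq t/8$ and lies in $\cI^{j+1,0}$. Moreover, at each time,
\[
|\zeta|+\rho|\nabla\zeta|\lesssim\kappa^C\rho^{3/2}\sup_x\rho|F| .
\]
\end{lemma}

\begin{proof}
Put $f=F/W_{m_0}$, so that $|f|\lesssim\rho^{-2d-1}$. Here and in the next lines we suppress the factor $\kappa^C\sup\rho|F|$. The function
\[
g_1(z)=\frac1\pi\int\frac{f(y)}{\bar z-\bar y}\,dy
\]
solves $\partial_zg_1=f$. Since the moments vanish, we may multiply the kernel by $(\bar y/\bar z)^{2d-1}$ when $|z|\ge1$. This gives $|g_1|\lesssim\rho^{-2d+\epsilon}$. Next put $g_2=-\frac14W_{m_0}^2g_1=O(\rho^{2d+\epsilon})$ and
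\[
g_3(z)=\frac1\pi\int_{|y|\le1}\frac{g_2(y)}{z-y}\,dy+\frac1\pi\int_{|y|>1}\Big(\frac zy\Big)^{2d+2}\frac{g_2(y)}{z-y}\,dy .
\]
Then $\partial_{\bar z}g_3=g_2$ and $|g_3|\lesssim\rho^{2d+1+\epsilon}$. So $\tilde\zeta=g_3/W_{m_0}$ solves $L\tilde\zeta=F$ and is $O(\rho^{1+\epsilon})$.

Interior elliptic estimates on balls of radius $\rho/2$ give the bounds for the spatial derivatives. Time derivatives are estimated by differentiating the formulas, since $\partial_t^kf$ is also orthogonal to the powers $z^l$ with $l\leq 2d-2$. Take $\zeta=\chi\tilde\zeta$. The commutator $[L,\chi]\tilde\zeta$ is $O(j,-1)$ and is supported in $t/8\le r\le t/4$.
\end{proof}

Since $\cR[m_0]=0$, the lemma applies to $F=-\cT[m_0]/W_{m_0}$ with $j=2$. We call the resulting function $\eta_0$. It satisfies \eqref{eq:sharp}, because $\rho|F|\lesssim\kappa^C(|\ddot m_0|+|\dot m_0|^2)$. Put
\[
\cP[m]=\chi\,\cT[m]/W_m+L_m\eta_0 .
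\]
By construction $\cP[m_0]\in\cI^{3,0}$.

\subsection{The wave correction}

The next lemma solves the wave equation with a solution that is small near the soliton. This is where the incoming radiation is chosen.

\begin{lemma}\label{lem:outer}
There is a linear operator $\cW$, continuous from $\cB^j$ to $\cA^j$ for every $j>\frac12$, such that $\Box\cW F=F$.
\end{lemma}

\begin{proof}
Take $\epsilon<j-\frac12$, and consider the advanced solution
\begin{equation}\label{eq:adv}
\psi_0(t,x)=\int_0^\infty\!\!\int_{|y|<\tau}\frac{F(t+\tau,x+y)}{2\pi\sqrt{\tau^2-|y|^2}}\,dy\,d\tau .
\end{equation}
At fixed $\tau$ the kernel is positive and has integral $\tau$. On the domain of integration,
\begin{equation}\label{eq:mono}
v(t+\tau,x+y)\ge\max(v(t,x),\tau),\qquad\sigma(t+\tau,x+y)\ge\sigma(t,x).
\end{equation}
So for $\gamma\geq0$, a source bounded by $v^{-5/2}\sigma^{-\gamma}$ produces a solution which is $O(v^{-1/2}\sigma^{-\gamma})$. By \eqref{eq:null} we may apply this to $\partial_t^kF$, and we get
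\[
|\partial_t^k\psi_0|\lesssim v^{-\frac12}\sigma^{\frac12-j-k+\epsilon}.
\]
In $r\le3t/4$ the right side is $O(t^{-j-k+\epsilon})$. There we apply interior estimates, at scale $t$, to
\begin{equation}\label{eq:ell}
\Delta\partial_t^k\psi_0=\partial_t^{k+2}\psi_0-\partial_t^kF .
\end{equation}
By induction they give $|\nabla_{t,x}^l\psi_0|\lesssim t^{-j-l+\epsilon}$ for $t/8\le r\le2t/3$. The $W^{2,p}$ estimates with large $p$ also give
\begin{equation}\label{eq:jet}
\big|\partial_t^k\big(\psi_0-c_0(t)-c_1(t)\cdot x\big)\big|\lesssim t^{-j-k+\epsilon}(r/t)^{2-\epsilon},\qquad r\le2t/3,
\end{equation}
with $c_0\in\cS^j$ and $c_1\in\cS^{j+1}$.

The function $(1-\chi)\psi_0$ solves the wave equation with source $(1-\chi)F-[\Box,\chi]\psi_0$. All $Z$ derivatives of this source are $O(v^{-5/2}\sigma^{1/2-j+\epsilon})$. Suppose first that $F$ has bounded support. Then $Z^l((1-\chi)\psi_0)$ vanishes for large $t$, so it is the advanced solution for its own source. Therefore
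\[
|Z^l\psi_0|\lesssim v^{-\frac12}\sigma^{\frac12-j+\epsilon}\qquad(r\ge t/4).
\]
The general case follows by cutting off $F$ at $t^2+r^2\sim T^2$ and letting $T\to\infty$.

It remains to remove $c_0$ and $c_1$. Put $C_1(t)=-\int_t^\infty c_1\in\cS^j$. Multiply $c_0$ and $C_1$ by a fixed cutoff which vanishes for $t\leq T_*$ and equals $1$ for $t\ge2T_*$, and define the free wave
\[
H(t,x)=\frac1{2\pi}\int_{S^1}\big[c_0(t+x\cdot e)+2e\cdot C_1(t+x\cdot e)\big]\,de .
\]
For $t\ge2T_*$ we have $H(t,0)=c_0(t)$ and $\nabla H(t,0)=c_1(t)$. Also $|\nabla_{t,x}^lH|\lesssim t^{-j-l+\epsilon}$ for $r\le2t/3$.

The function $H$ is a sum of integrals $\int C(t+x\cdot e)\varphi(e)\,de$, with $\varphi$ smooth and $C\in\cS^j$ vanishing on $(-\infty,T_*]$. Each field $Z$ preserves this form. This is clear for translations and scaling. For the rotation and the boosts we integrate by parts in the angle $\theta$ of $e$, using for the boosts the identity
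\[
(t\partial_i+x_i\partial_t)\,C(t+x\cdot e)=e_i\,(t+x\cdot e)\,C'(t+x\cdot e)+(\partial_\theta e_i)\,\partial_\theta\big[C(t+x\cdot e)\big].
\]
The variable $y=x\cdot e$ is distributed with density $\pi^{-1}(r^2-y^2)^{-1/2}$. Splitting at $y=r/2$, we obtain for $r\ge t/4$
\[
|Z^lH|\lesssim v^{-j+\epsilon}+r^{-\frac12}\int_0^\infty(\sigma+y)^{-j+\epsilon}y^{-\frac12}\,dy\lesssim v^{-\frac12}\sigma^{\frac12-j+\epsilon}.
\]

Set $\cW F=\psi_0-H$. By \eqref{eq:jet} and $\rho\geq1$, we have $|\partial_t^k\cW F|\lesssim t^{-j-2-k+2\epsilon}\rho^2$ for $r\le2t/3$. Equation \eqref{eq:ell} holds for $\cW F$ as well. Applying interior estimates to it on balls of radius comparable to $\rho$, by induction on the number of spatial derivatives, gives $\cW F=O(j+2,2)$.
\end{proof}

To transfer this solution to our frame we use the function $\mu=f_2^2/W$ associated with $m_0$. It equals $(z/\bar z)^d$ for $r\ge t/4$, and multiplication by $\mu$ or $\bar\mu$ preserves $\cA^j$ and $\cB^j$. Moreover
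\[
1-|\mu|^2\in\cI^{0,-2},\qquad D_\alpha\mu=-2f_2\bar f_1W^{-1}B_\alpha\in\cI^{0,-3}.
\]
The first line of \eqref{eq:L} therefore gives
\begin{equation}\label{eq:transfer}
\cL(\mu\cW G)-\mu G\in\cI^{j+2,-2}\qquad\text{for }G\in\cB^j .
\end{equation}

\subsection{The higher order corrections}

Let $X^j=\cS^j\times\cI^{j+2,1}\times\cB^j$, where the first factor takes values in $\C^{2d-1}$. For $\Theta=(\nu,\zeta,G)\in X^1$ put
\begin{align*}
\cE[\Theta]&=\cE\big(m_0+(0,\nu),\ \eta_0+\zeta+\mu\cW G\big),\\
\cD\Theta&=\cP'\nu+L\zeta+\cL(\mu\cW G).
\end{align*}
Here $\cP'\nu$ is the derivative of $\cP$ at $m_0$ in the direction $(0,\nu)$. We tacitly cut off $\nu$ to large times, so that \eqref{eq:kappa} applies. This affects $\cE[\Theta]$ only on a compact set, and hence only by an element of every $\cB^j$.

\begin{lemma}\label{lem:step}
Let $j\ge1$.
\begin{itemize}
\item[(a)] $\cE[0]\in\cB^1$.
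\item[(b)] If $\Theta\in X^1$ and $\tilde\Theta\in X^j$, then $\cD\tilde\Theta\in\cB^j$ and
\[
\cE[\Theta+\tilde\Theta]-\cE[\Theta]-\cD\tilde\Theta\in\cB^{j+1}.
\]
\item[(c)] For each $F\in\cB^j$ there is $\Theta\in X^j$ with $\cD\Theta+F\in\cB^{j+1}$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:L} and \eqref{eq:coeff},
\begin{equation}\label{eq:LL}
(\cL_m-L_m)\zeta\in\cI^{i+1,0}\qquad\text{for }\zeta\in\cI^{i,1}.
\end{equation}
Indeed, for $r\le t/8$ only the terms with time derivatives remain, and these are $O(i+2,1)$. For $r\geq t/8$ the bound $O(i,-1)$ is enough.

Write $\eta_1=\zeta+\mu\cW G=O(3,2)$ and $\eta=\eta_0+\eta_1=O(2,1)$. In the region $r\le t/2$ we split
\[
\cE(m,\eta)=\cP[m]+\Big(e_m-\chi\frac{\cT[m]}{W_m}\Big)+(\cL_m-L_m)\eta_0+\cL_m\eta_1+\cN_m(\eta).
\]
The second term is $O(2,-1)$ and is supported in $r\ge t/8$, so it is $O(3,0)$. The third and fourth terms are also $O(3,0)$. By \eqref{eq:N} the fifth is $O(4,-1)$. For $\Theta=0$ all terms vanish in $r\ge t/4$, and $\cP[m_0]\in\cI^{3,0}$. This proves (a).

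For (b), let $\tilde\Theta=(\tilde\nu,\tilde\zeta,\tilde G)$. We have $\cP'\tilde\nu,\,L\tilde\zeta\in\cI^{j+2,-1}$, so $\cD\tilde\Theta\in\cB^j$ by \eqref{eq:transfer}. Adding $\tilde\nu$ to $m$ changes the last four terms above by $O(j+3,0)$. Since $m-m_0\in\cS^1$, it changes $\cP[m]$ by $\cP'\tilde\nu+O(j+3,-1)$. Adding $\tilde\eta=\tilde\zeta+\mu\cW\tilde G=O(j+2,2)$ to $\eta$ changes each term in \eqref{eq:N} by $O(j+4,0)$. It changes the linear term by
\[
\cL_m\tilde\eta=\cL\tilde\eta+O(j+3,0)=L\tilde\zeta+\cL(\mu\cW\tilde G)+O(j+3,0),
\]
where we used \eqref{eq:LL}. This proves the required bound for $r\le t/2$.

For $r\ge t/4$ the stereographic coordinate is $\cW G$, and $\cD\tilde\Theta=\mu\tilde G$. What remains is the variation of the nonlinear term in \eqref{eq:R}. It is at least cubic, with one factor in $\cA^j$ and two factors in $\cA^1$. By \eqref{eq:null} it satisfies the bounds of $\cB^{j+2}$.

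To prove (c), take $G=-\bar\mu F$. By \eqref{eq:transfer},
\[
F_1:=F+\cL(\mu\cW G)\in\cI^{j+2,-2},\qquad M(F_1)\in\cS^{j+2}.
\]
We choose $\nu$ to cancel these moments. Differentiate the identity
\[
M_m(\cP[m])=\cR[m]-M_m\big((1-\chi)\cT[m]/W_m\big)
\]
at $m_0$ in the direction $(0,\nu)$, with $\nu\in\cS^j$. The last term contributes an element of $\cS^{j+3}$, since its integrand decays like $r^{-3}$. So does the term in which the derivative falls on $M_m$ on the left, since $\cP[m_0]\in\cI^{3,0}$. Hence, by \eqref{eq:red},
\[
M(\cP'\nu)=J(m_0)\big(\ddot\nu+c_1\dot\nu+c_2\nu\big)\mod\cS^{j+3}.
\]
By (i), the real linear maps $tc_1$ and $t^2c_2$ tend to zero, together with all their $t\partial_t$ derivatives. Put $F_2=-J(m_0)^{-1}M(F_1)\in\cS^{j+2}$. For large $t$ the equation
\[
\nu(t)=\int_t^\infty(t_1-t)\big(F_2-c_1\dot\nu-c_2\nu\big)(t_1)\,dt_1
\]
is solved by contraction in the norm $\sup t^{j-\epsilon}(|\nu|+t|\dot\nu|)$. The solution does not depend on the small number $\epsilon$. Differentiating the equation shows that $\nu\in\cS^j$.

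Now $F_1+\cP'\nu\in\cI^{j+2,-1}$ has moments in $\cS^{j+3}$. We cancel them exactly by subtracting $W_{m_0}\chi_0\sum_{k\le2d-2}b_k(t)z^k$, where $\chi_0\ge0$ is a fixed radial bump function and $b_k\in\cS^{j+3}$. This term lies in $\cB^{j+1}$. Lemma \ref{lem:inner}, applied to the negative of what is left, provides $\zeta$.
\end{proof}

By induction we obtain $\Theta_j\in X^j$ with $\cE[\Theta_1+\dots+\Theta_{k-1}]\in\cB^k$ for all $k$. To sum the series, let $\vartheta$ be a smooth function which vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Let $\vartheta_T\Theta$ be obtained by multiplying $\nu$ and $\zeta$ by $\vartheta(t/T)$, and $G$ by $\vartheta\big((t^2-r^2)/(tT)\big)$. If $\Theta\in X^j$, then $\Theta-\vartheta_T\Theta$ lies in every $X^k$, and $\vartheta_T\Theta\to0$ in $X^{j-1/4}$ as $T\to\infty$. So for sufficiently large $T_j$ the series
\[
\Theta=(\nu,\zeta,G)=\sum_{j\ge1}\vartheta_{T_j}\Theta_j
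\]
converges, and $\Theta-(\Theta_1+\dots+\Theta_{k-1})\in X^k$ for every $k$. By Lemma \ref{lem:step}(b),
\begin{equation}\label{eq:Binfty}
\cE[\Theta]\in\bigcap_k\cB^k .
\end{equation}
By increasing the $T_j$ we can also make $G$ as small as we wish in $\cB^{3/4}$. The topology of $\cA^{3/4}$ controls $\sup_t\|\nabla_{t,x}\cdot\|_{L^2}$, by \eqref{eq:null}. Thus we may assume that $\psi=\cW G$ satisfies $\sup_t\|\nabla_{t,x}\psi\|_{L^2}<\delta$. We now fix $m=m_0+(0,\nu)$, which satisfies (i).

\subsection{The corrections near the light cone}

The error \eqref{eq:Binfty} decays rapidly in $\sigma$, but not yet in $v$. For $\gamma\geq\frac12$ define two more spaces by the following bounds, required for all $l,N$ on the whole region $t\ge T_*$:
\[
\cA_\gamma:\ |Z^lf|\lesssim v^{-\gamma}\sigma^{-N},\qquad\quad\cB_\gamma:\ |Z^lf|\lesssim v^{-\gamma-2}w^{-1}\sigma^{-N}.
\]
Then \eqref{eq:Binfty} says that the error lies in $\cB_{1/2}$.

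We claim that the advanced solution \eqref{eq:adv} maps $\cB_\gamma$ to $\cA_{\gamma+1/4}$. At fixed $\tau$ the kernel has $L^{4/3}$ norm $C\tau^{1/2}$. The $L^4$ norm of $w^{-1}$ over any disk of radius $\tau$ is $O(\tau^{1/4})$. Indeed, each circle about the origin meets this disk in an arc of length $O(\tau)$, and $\int w^{-4}dr\lesssim1$. By H\"older's inequality and \eqref{eq:mono}, the solution is bounded by
\[
C\sigma^{-N}\int_0^\infty\tau^{3/4}\max(v,\tau)^{-\gamma-2}\,d\tau\lesssim v^{-\gamma-1/4}\sigma^{-N}.
\]
The same bound holds after commuting with $Z^l$, which proves the claim.

Suppose that the current error is $F\in\cB_\gamma$. Add $\mu\psi'$ to $\eta$, where $\psi'\in\cA_{\gamma+1/4}$ is the advanced solution with source $-\bar\mu F$. For $r\le t/2$ all new terms decay faster than any power of $t$. For $r\ge t/4$ the new error is the variation of the nonlinear term in \eqref{eq:R}. It has one factor in $\cA_{\gamma+1/4}$, and two factors whose $Z$ derivatives are $O(v^{-1/2})$. By \eqref{eq:null} the new error lies in $\cB_{\gamma+1/4}$.

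Iterate this step, and sum the corrections as before, now with cutoffs $\vartheta(\sqrt{t^2+r^2}/T_j)$. The sum $\psi''$ lies in $\cA_{3/4}$. For each $\gamma$, it differs from all sufficiently long partial sums by an element of $\cA_\gamma$. Therefore
\[
\eta_*=\eta_0+\zeta+\mu\psi+\mu\psi''
\]
satisfies (iv), and (ii) holds as well. Finally, \eqref{eq:null} gives $\|\nabla_{t,x}\psi''\|_{L^2}\lesssim t^{-1/4}$, which proves (iii). The proof of Theorem \ref{thm:approx} is complete.

\section{Interlude: some geometry of rational maps}

Here we show that horizontal motion changes the shape. For $m=(p,q)\in\cM$ consider the two holomorphic deformations
\[
\lambda\mapsto\lambda^d\,(p,q)(z/\lambda),\qquad\omega\mapsto m_\omega=\big(\omega^{d-1}p(z/\omega),\ \omega^dq(z/\omega)\big).
\]
Let $\Lambda$ and $Y$ be their derivatives at $\lambda=1$ and $\omega=1$. The first deformation is dilation. The second preserves $a$, so $Y$ is vertical.

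\begin{lemma}\label{lem:dilation}
If $d\ge2$, then $\langle\Lambda,Y\rangle>0$. In particular $\Lambda$ is never horizontal.
\end{lemma}

\begin{proof}
Let $f=\partial_{\bar\omega}\log W_{m_\omega}|_{\omega=1}$. For any family depending holomorphically on $\lambda$ and $\omega$, Lagrange's identity gives
\begin{equation}\label{eq:FS}
\partial_\lambda\partial_{\bar\omega}\log W_m=\pi_m(\partial_\lambda m)\,\overline{\pi_m(\partial_\omega m)}\,W_m^{-2}.
\end{equation}
Under dilation, $\partial_\lambda\log W_m=d-z\partial_z\log W_m$ at $\lambda=1$. So the integrand of $\langle\Lambda,Y\rangle$ is $-z\partial_zf$. Integrating by parts,
\[
-\int_{|z|<\varrho}z\partial_zf\,dx=\int_{|z|<\varrho}f\,dx-\frac{\varrho^2}2\int_0^{2\pi}f(\varrho e^{i\theta})\,d\theta .
\]
Write $Y=(Y_1,Y_2)$, where $\deg Y_1\le d-2$ and $\deg Y_2\le d-1$. Then
\[
f=(p\bar Y_1+q\bar Y_2)/W_m=\overline{Y_2/q}+O(r^{-3}).
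\]
Since $Y_2/q$ has mean zero on large circles, the boundary term tends to zero. Hence
\[
\langle\Lambda,Y\rangle=\lim_{\varrho\to\infty}\partial_{\bar\omega}\Phi_\varrho(1),\qquad\Phi_\varrho(\omega)=\int_{|z|<\varrho}\log W_{m_\omega}\,dx .
\]

The function $\Phi_\varrho$ depends only on $|\omega|$, and it is bounded above as $\omega\to0$. By \eqref{eq:FS} it is convex in $\log|\omega|$, and its second derivative in this variable increases with $\varrho$. It follows that $\Phi_\varrho$ is nondecreasing. The second derivative is strictly positive at $|\omega|=1$. Indeed, with $R=p/q$ we have $\pi_m(Y)=-q^2(zR)'$, which vanishes identically only if $R=a/z$. Therefore $\partial_{\bar\omega}\Phi_\varrho(1)$ is bounded below by a positive constant for $\varrho\ge1$.
\end{proof}

\begin{prop}\label{prop:curves}
Let $d\ge2$.
\begin{itemize}
\item[(a)] Every $m\in\cM$ is the initial point of a horizontal arc which contains points $m'$, arbitrarily close to $m$, such that $U_{m'}$ is not congruent to $U_m$.
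\item[(b)] There is a smooth positive function $\lambda(b)$ such that the curve $b\mapsto R_b(z/\lambda(b))$, $0<b<\infty$, is horizontal.
\end{itemize}
\end{prop}

\begin{proof}
(a) A congruence between two elements of $\cM$ fixes their common value at infinity and preserves holomorphy. So the congruence class of $R=p/q$ in $\cM$ is an orbit of the Lie group generated by $R\mapsto e^{i\theta}R(\alpha z+\beta)$ and $R\mapsto\overline{R(\bar z)}$. Its tangent space at $R$ is $V+\R\,iR$, where $V=\{(\alpha z+\beta)R':\alpha,\beta\in\C\}$.

Let $X=(1,h(m))$ be the horizontal vector field. If $X$ and $iX$ were both tangent to the orbit at $m$, then $X$ would lie in the complex subspace $V$. Translations are vertical, so $X$ would be a nonzero multiple of the dilation about some point. Since horizontality is invariant under translations, this contradicts Lemma \ref{lem:dilation}. Hence the integral curve of $X$ or of $iX$ through $m$ is not tangent to the orbit, and no initial segment of it is contained in the orbit.

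(b) The map $R_b(z/\lambda)$ corresponds to $m=(\lambda z^{d-1},z^d-b\lambda^d)$. On this family, $\Lambda=\lambda\partial_\lambda$ and $Y=d\,b\,\partial_b$. Let $\omega=e^{2\pi i/d}$. The symmetry $m\mapsto m_\omega$ fixes each member of the family, and it preserves $a$ and the form $\langle\cdot,\cdot\rangle$. So it fixes the horizontal vectors. The tangent vectors which it fixes are the complex combinations of $\Lambda$ and $Y$. Thus the horizontal line is spanned by $\Lambda-kY$, where $k=\langle\Lambda,Y\rangle/\langle Y,Y\rangle$. By Lemma \ref{lem:dilation} we have $k>0$, and by scaling $k$ depends only on $b$. It suffices to solve $b\,\partial_b\log\lambda=-1/(d\,k(b))$.
\end{proof}

\section{Construction of the exact solution}

Let $m$ and $\eta_*$ be given by Theorem \ref{thm:approx}. From now on $\cL$, $\cN$, $A$, $B$ and $\kappa$ refer to this curve $m$, and $\|\cdot\|$ is the norm of $L^2(\R^2)$. We look for $\phi$ with $\cE(m,\eta_*+\phi)=0$. This is the semilinear wave equation
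\begin{equation}\label{eq:phi}
\cL\phi+\cN'(\eta_*)\phi=-\cE_*-\cN_2(\phi).
\end{equation}
Here $\cE_*=\cE(m,\eta_*)$, and $\cN_2$ vanishes to second order in $(\phi,\nabla_{t,x}\phi)$.

\subsection{The linear estimate}

We use the modified time derivative
\[
\tilde D_t\phi=W^{-1}\partial_t(W\phi)=(D_t+2A_t)\phi
\]
and the energy
\[
\bH^2=\|\tilde D_t\phi\|^2+4\|D_{\bar z}\phi\|^2+t^{-2}\|\phi\|^2 .
\]

\begin{lemma}\label{lem:energy}
If $\phi$ is a smooth function of $t$ with values in $H^2(\R^2)$, then
\[
\Big|\frac d{dt}\bH^2\Big|\lesssim t^{-1}\bH^2+\bH\,\big\|\cL\phi+\cN'(\eta_*)\phi\big\| .
\]
\end{lemma}

\begin{proof}
Property (i) gives, with no loss of $t^\epsilon$,
\[
|A_t|+|B_t|\lesssim t^{-1},\qquad|\partial_tA_t|\lesssim t^{-2}.
\]
The functions $A_{\bar z}$ and $B_{\bar z}$ lie in $\cI^{2,0}$ and are supported in $r\ge t/8$. So by \eqref{eq:L},
\[
\cL\phi=\tilde D_t^2\phi-4D_zD_{\bar z}\phi+O\big(t^{-1}|\tilde D_t\phi|+t^{-2}|\phi|\big).
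\]
By \eqref{eq:curv} we have $D_{\bar z}\phi=W^{-1}\partial_{\bar z}(W\phi)-2A_{\bar z}\phi$. Hence
\[
[\tilde D_t,D_{\bar z}]=-2\partial_tA_{\bar z}=O(t^{-2}).
\]
Moreover $\frac d{dt}\|f\|^2=2\,\mathrm{Re}\int\bar f\tilde D_tf\,dx+O(t^{-1}\|f\|^2)$ for any $f$, and the adjoint of $D_{\bar z}$ is $-D_z$. Together these facts give
\[
\Big|\frac d{dt}\bH^2\Big|\lesssim t^{-1}\bH^2+\bH\|\cL\phi\| .
\]

It remains to show that $\|\cN'(\eta_*)\phi\|\lesssim t^{-1}\bH$. By \eqref{eq:curv},
\[
\|D_zf\|^2=\|D_{\bar z}f\|^2+2\int\big(|B_z|^2-|B_{\bar z}|^2\big)|f|^2\,dx .
\]
We have $|B|\lesssim\kappa^C\rho^{-2}$. Applying the identity to $\phi$ and to $(1-\chi)\phi$, we obtain
\begin{equation}\label{eq:grad}
\|D_{t,x}\phi\|\lesssim\kappa^Ct\,\bH,\qquad\|D_{t,x}\phi\|_{L^2(r\ge t/4)}\lesssim\bH .
\end{equation}

Consider first the region $r\le t/2$. By \eqref{eq:N}, the coefficients of $\phi$ and $D\phi$ in $\cN'(\eta_*)\phi$ are bounded by a multiple of
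\[
|B|\big(|\eta_*|+|D\eta_*|\big)+|\eta_*||e_m|+|\eta_*|^2|B|^2+|\eta_*||D\eta_*|+|D\eta_*|^2 .
\]
In the first product, the contribution of $\eta_0$ and its spatial derivatives is $O(\kappa^{-N}t^{-2})$ for every $N$, by \eqref{eq:sharp}. All other contributions are $O(t^{-3+\epsilon})$, by (ii) and \eqref{eq:coeff}. The first bound in \eqref{eq:grad} now gives the claim in this region.

For $r\ge t/4$ put $R_*=(\bar z/z)^d\eta_*$. By \eqref{eq:R}, \eqref{eq:null} and (ii),
\[
|\cN'(\eta_*)\phi|\lesssim|R_*||\nabla_{t,x}R_*||D\phi|+|\partial^\alpha R_*\partial_\alpha R_*||\phi|\lesssim t^{-1}|D\phi|+t^{-2}|\phi| .
\]
We conclude with the second bound in \eqref{eq:grad}.
\end{proof}

\subsection{The nonlinear problem}

Put $\bM_k=\|\phi\|_{H^{k+1}}+\|\phi_t\|_{H^k}$.

\begin{prop}\label{prop:exact}
There are $T_0$ and a smooth solution $\phi$ of \eqref{eq:phi} on $[T_0,\infty)\times\R^2$ such that $\bM_k(t)\le C_{k,N}t^{-N}$ for all $k,N$.
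\end{prop}

\begin{proof}
Solve \eqref{eq:phi} backward from $\phi=\phi_t=0$ at a large time $T$. The coefficients are smooth, and each of their derivatives is $O(t^\epsilon)$. By the standard local theory \cite{Ho}, the solution exists and stays in all Sobolev spaces as long as $\bM_2$ is bounded. Suppose that $\bM_2\le t^{-4}$ on an interval $[T',T]$. The constants below do not depend on $T'$ or $T$.

Since $\bM_2$ controls $\phi$ and $\nabla_{t,x}\phi$ in $L^\infty$, Moser's inequality gives
\[
\|\cN_2(\phi)\|_{H^k}\lesssim_kt^\epsilon\,\bM_2\bM_k\lesssim_k t^{-3}\bM_k .
\]
By \eqref{eq:grad} we have $\bM_0\lesssim t^2\bH$, so that $\|\cN_2(\phi)\|\lesssim t^{-1}\bH$. Lemma \ref{lem:energy}, Gronwall's inequality and (iv) yield
\[
\bH(t)\lesssim\int_t^T(t_1/t)^C\|\cE_*(t_1)\|\,dt_1\lesssim_Nt^{-N}.
\]
This proves the desired bound for $k=0$.

For $k\ge1$ let $\bE_k^2=\sum\|D_{t,x}D_x^k\phi\|^2$, where $D_x^k$ runs over the products of $k$ spatial covariant derivatives. Then $\bM_k\lesssim_k\bE_k+t\bM_{k-1}$. Apply $D_x^k$ to \eqref{eq:phi}, using the first line of \eqref{eq:L}. By \eqref{eq:curv}, the commutator $[D^\alpha D_\alpha,D_x^k]\phi$ contains at most $k$ derivatives of $\phi$, and at most one of them is a time derivative. The only linear terms with $k+1$ derivatives come from $\cN'(\eta_*)$. Their coefficients are $O(t^{-1})$, by the proof of Lemma \ref{lem:energy}. The usual energy identity for $D^\alpha D_\alpha$ therefore gives
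\[
\Big|\frac d{dt}\bE_k^2\Big|\lesssim_kt^{-1}\bE_k^2+t\,\bE_k\big(\bM_{k-1}+\|\cE_*\|_{H^k}\big).
\]
By Gronwall's inequality and induction on $k$, we obtain $\bM_k\le C_{k,N}t^{-N}$ for all $k,N$.

Choose $T_0\geq T_*$ with $T_0\ge2C_{2,5}$. Then the assumption $\bM_2\le t^{-4}$ improves by a factor of two for $t\ge T_0$. So the solution exists on $[T_0,T]$ and satisfies these bounds. Letting $T\to\infty$ along a subsequence, and using the Arzel\`a--Ascoli theorem, gives the result.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $u$ be the wave map defined by $\bP=\bff+(\eta_*+\phi)\bff^\perp$, and let $u^0$ be the map defined by $\bff$. By (ii), \eqref{eq:coeff} and Proposition \ref{prop:exact},
\[
\|\nabla_{t,x}(u-u^0)\|_{L^2(r\le t/2)}+\|\partial_tu^0\|+\|\nabla(u^0-U_m)\|+\|\nabla U_m\|_{L^2(r\geq t/2)}\lesssim t^{-1+\epsilon}.
\]
By (i) we also have $\|\nabla(U_m-U_{\Gamma(s)})\|\lesssim\kappa^C|m-\Gamma(s)|\to0$.

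For $r\ge t/2$ the stereographic coordinate $R$ of $u$ tends to zero uniformly, and it has bounded energy. There $u=(2R,-1)+O(|R|^2)$ in $\C\times\R=\R^3$. Together with (iii), this gives
\[
\|\nabla_{t,x}(u-(2\psi,0))\|_{L^2(r\ge t/2)}\to0 .
\]
Since $\psi\in\cA^1$, its energy in $r\le t/2$ tends to zero. Since $\Box\psi\in\cB^1$, we have $\|\Box\psi\|\lesssim t^{-2+\epsilon}$, which is integrable in time. Hence $(2\psi,0)$ is asymptotic in the energy norm to a free wave $u_L$, and $E(u_L)\le2\delta^2$.

This proves $u\simeq U_{\Gamma(s)}+u_L$. Asymptotically the two terms carry their energy in disjoint regions, so $E(u)=4\pi d+E(u_L)$. The theorem follows after renaming $\delta$ and translating time.
\qed

\subsection{Proofs of Theorems \ref{thm:number} and \ref{thm:shape}}

Given $t_n\to\infty$, call a \emph{profile along $t_n$} any nonconstant map whose gradient is a weak $L^2$ limit of $\lambda_n(\nabla u)(t_n,x_n+\lambda_nx)$ along a subsequence, for some $\lambda_n>0$ and $x_n\in\R^2$. We identify maps that differ by a constant. A free wave of finite energy contributes nothing to these limits, by density and the dispersive estimate. So if \eqref{eq:SR} holds, the separation of the parameters shows that the profiles along \emph{every} sequence are, up to congruence, exactly $U_1,\dots,U_J$. On the other hand, suppose that $u\simeq U+u_L$ and that $U(t_n)$ is a fixed harmonic map. Then this map is the only profile along $t_n$, up to congruence.

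For Theorem \ref{thm:number}, apply Theorem \ref{thm:main} to the curve of Proposition \ref{prop:curves}(b). Parametrize it by a smooth function $b(s)$ with $\liminf b=0$ and $\limsup b=\infty$. Along times at which $b=1$, the only profile has degree $d$. We have
\[
R_b(z)=\frac1d\sum_{y^d=b}\frac1{z-y}.
\]
So as $b\to\infty$ the map splits into $d$ separated copies of $1/(dz)$. As $b\to0$ it converges to $1/z$ away from the origin, while $R_b(b^{1/(d-1)}z)\to-z^{d-1}$. In both cases these solitons account for the whole energy $4\pi d$ of $R_b$. The profiles thus depend on the sequence of times, and \eqref{eq:SR} fails.

For Theorem \ref{thm:shape}, we may assume that $U_*=U_m$ with $m\in\cM$. Take $m'$ as in Proposition \ref{prop:curves}(a), so close to $m$ that the arc between them lies within $\delta/3$ of $U_*$ in the energy norm. Let $\Gamma$ run back and forth along this arc, and apply Theorem \ref{thm:main} with $E(u_L)$ sufficiently small. After a translation in time, the solution stays within $\delta$ of $U_*$. Its only profile is $U_m$ along one sequence of times and $U_{m'}$ along another. So \eqref{eq:SR} fails again.
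\qed

\begin{thebibliography}{99}

\bibitem{Co} R. C\^ote, \emph{On the soliton resolution for equivariant wave maps to the sphere}, Comm. Pure Appl. Math. 68 (2015).

\bibitem{DJKM} T. Duyckaerts, H. Jia, C. Kenig, F. Merle, \emph{Universality of blow up profile for small blow up solutions to the energy critical wave map equation}, Int. Math. Res. Not. (2018).

\bibitem{DKMM} T. Duyckaerts, C. Kenig, Y. Martel, F. Merle, \emph{Soliton resolution for critical co-rotational wave maps and radial cubic wave equation}, Comm. Math. Phys. 391 (2022).

\bibitem{EM} M. Engelstein, D. Mendelson, \emph{Non-uniqueness of bubbling for wave maps}, arXiv:2005.14128.

\bibitem{GK} C. Gao, J. Krieger, \emph{Optimal polynomial blow up range for critical wave maps}, Commun. Pure Appl. Anal. 14 (2015).

\bibitem{Gr} R. Grinis, \emph{Quantization of time-like energy for wave maps into spheres}, Comm. Math. Phys. 352 (2017).

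\bibitem{Hi} P. Hintz, \emph{Gluing small black holes along timelike geodesics I: formal solution}, preprint (2023).

\bibitem{Ho} L. H\"ormander, \emph{Lectures on nonlinear hyperbolic differential equations}, Springer, 1997.

\bibitem{HK} S. Hwang, K. Kim, \emph{Construction of infinite time bubble tower solutions to critical wave maps equation}, arXiv:2603.01793.

\bibitem{JK} J. Jendrej, J. Krieger, \emph{Concentric bubbles concentrating in finite time for the energy critical wave maps equation}, preprint (2025).

\bibitem{JL} J. Jendrej, A. Lawrie, \emph{Soliton resolution for energy-critical wave maps in the equivariant case}, J. Amer. Math. Soc. 38 (2025).

\bibitem{JLR} J. Jendrej, A. Lawrie, C. Rodriguez, \emph{Dynamics of bubbling wave maps with prescribed radiation}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\bibitem{JiK} H. Jia, C. Kenig, \emph{Asymptotic decomposition for semilinear wave and equivariant wave map equations}, Amer. J. Math. 139 (2017).

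\bibitem{Ka} I. Kadar, \emph{Smooth finite time singularity formation without quantization}, arXiv:2603.14985.

\bibitem{KMS} J. Krieger, S. Miao, W. Schlag, \emph{A stability theory beyond the co-rotational setting for critical wave maps blow up}, arXiv:2009.08843.

\bibitem{KP} J. Krieger, J. M. Palacios, \emph{Long finite time bubble trees for two co-rotational wave maps}, arXiv:2602.22825.

\bibitem{KST} J. Krieger, W. Schlag, D. Tataru, \emph{Renormalization and blow up for charge one equivariant critical wave maps}, Invent. Math. 171 (2008).

\bibitem{Ma} N. Manton, \emph{A remark on the scattering of BPS monopoles}, Phys. Lett. B 110 (1982).

\bibitem{Pi1} M. Pillai, \emph{Infinite time blow-up solutions to the energy critical wave maps equation}, Mem. Amer. Math. Soc. 284 (2023).

\bibitem{Pi2} M. Pillai, \emph{Global, non-scattering solutions to the energy critical wave maps equation}, Comm. Math. Phys. (2023).

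\bibitem{RR} P. Rapha\"el, I. Rodnianski, \emph{Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang--Mills problems}, Publ. Math. Inst. Hautes \'Etudes Sci. 115 (2012).

\bibitem{RS} I. Rodnianski, J. Sterbenz, \emph{On the formation of singularities in the critical $O(3)$ $\sigma$-model}, Ann. of Math. 172 (2010).

\bibitem{Sp} J. M. Speight, \emph{The adiabatic limit of wave map flow on a two-torus}, Trans. Amer. Math. Soc. 367 (2015).

\bibitem{ST} J. Sterbenz, D. Tataru, \emph{Regularity of wave-maps in dimension $2+1$}, Comm. Math. Phys. 298 (2010).

\bibitem{St} M. Struwe, \emph{Equivariant wave maps in two space dimensions}, Comm. Pure Appl. Math. 56 (2003).

\bibitem{Tao} T. Tao, \emph{Global regularity of wave maps II. Small energy in two dimensions}, Comm. Math. Phys. 224 (2001).

\bibitem{To} P. Topping, \emph{Winding behaviour of finite-time singularities of the harmonic map heat flow}, Math. Z. 247 (2004).

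\bibitem{Wa} R. S. Ward, \emph{Slowly-moving lumps in the $CP^1$ model in $(2+1)$ dimensions}, Phys. Lett. B 158 (1985).

\end{thebibliography}

\end{document}
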